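# Quasi-isometric nilpotent Lie groups of dimension at most six are isomorphic

Claude

*Autonomous unpublished manuscript*

**Abstract.** It is conjectured that quasi-isometric simply connected nilpotent Lie groups are isomorphic. We prove this in dimension at most six. We also prove it, in every dimension, when one of the groups is a semidirect product ℝⁿ⋊ℝ, a full unitriangular group, or a group with a sufficiently rigid asymptotic cone.

## 1. Introduction

Throughout, G and H are simply connected nilpotent Lie groups with left-invariant Riemannian metrics and Lie algebras 𝔤 and 𝔥. We write 𝔥 = 𝔥¹ ⊃ 𝔥² ⊃ ⋯ for the lower central series, gr 𝔥 = V₁⊕⋯⊕V_s for the associated graded algebra, and Ĥ for the corresponding Carnot group.

Call H **QI-rigid** if every G quasi-isometric to H is isomorphic to H. The classification conjecture for nilpotent groups says that every H is QI-rigid; see [FM, Co].

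### Previous results

- Pansu [P1, P2] proved that gr 𝔥 is a quasi-isometry invariant. This settles nilpotency class at most 2.
- Shalom [Sh] proved invariance of the Betti numbers, and Sauer [Sa] of the real cohomology algebra. Gotfredsen and Kyed [GK] removed the assumption that lattices exist. See [AY] for another proof and [MST] for a recent refinement.
- Dehn functions separate certain central products with the same cone [LPT, GLP].

To my knowledge the conjecture remained open already in dimension five. Consider

$$L_{5,7}:\ [x_1,x_i]=x_{i+1}\ (i=2,3,4),\qquad L_{5,6}:\ \text{the same, and }[x_2,x_3]=x_5 .$$

These have the same graded algebra and isomorphic cohomology algebras.

The preprint [Da] announces the full conjecture. It deduces it from the assertion that integrable measure equivalence determines the Malcev completion. That assertion is incompatible with [DLT, Theorem 1.4], by which nilpotent groups with the same graded algebra are Lᵖ orbit equivalent for some p>1. We therefore regard the conjecture as open.

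### New results

**Theorem A.** Every H of dimension at most 6 is QI-rigid.

The main ingredient is a new invariant. It applies, for instance, to every filiform group of dimension at least 4.

**Theorem B.** Suppose 𝔥 has class at least 3 and has an ideal 𝔳 of codimension one with [𝔳,𝔳] ⊂ 𝔥⁴. If G is quasi-isometric to H, then 𝔤 has such an ideal 𝔳′, and

$$\mathfrak g/[\mathfrak v',\mathfrak v']\cong\mathfrak h/[\mathfrak v,\mathfrak v].$$

For the next theorem, let k(𝔥) be the least m for which some nonzero Y ∈ V_m⊗ℂ has rank(ad Y) ≤ 1 on gr 𝔥⊗ℂ.

**Theorem C.** Suppose that every bi-Lipschitz homeomorphism of Ĥ is a graded automorphism followed by a translation. Put k = k(𝔥). If G is quasi-isometric to H, then

$$\mathfrak g/[\mathfrak g^k,\mathfrak g^k]\cong\mathfrak h/[\mathfrak h^k,\mathfrak h^k].$$

In particular, H is QI-rigid if 𝔥ᵏ is abelian.

**Corollary D.** The following groups are QI-rigid.

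1. Every nilpotent group ℝⁿ⋊ℝ, including all model filiform groups.
2. The group of real upper unitriangular n×n matrices, for every n.
3. Every group with Lie algebra 𝔣/𝔯 of the following kind. The algebra 𝔣 is free nilpotent of class s on r ≥ 2 generators. The ideal 𝔯 lies in 𝔣ᵈ, where max(4,(s+3)/2) ≤ d ≤ s. The image of 𝔯 in 𝔣ᵈ/𝔣ᵈ⁺¹ has finite stabilizer in PGL_r(ℝ).

By the theorems of Gromov and Malcev, a finitely generated group quasi-isometric to a QI-rigid H is virtually a lattice in H. We do not prove the conjecture in general.

### Method

Bader and Rosendal [BR] use a partition of unity to replace a coarse equivalence by a Lipschitz map into probability measures. They then take the closure of its two-sided translates.

We use such a partition of unity for a preliminary smoothing (Lemma 1). Our main step is to *magnify* translates of the smoothed map before taking limits. The magnification factor is the deviation of a chosen component of the map from a homomorphism. The limits satisfy exact differential equations, and these force the deviation on balls of radius R to be R^{o(1)}. At that precision, averaging produces a Lie algebra homomorphism.

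## 2. Translates, blow-downs and averaging

Assume G and H are quasi-isometric. They have the same dimension and the same class s. Choose complements to the terms of the lower central series. This identifies 𝔥 with gr 𝔥, and H with Ĥ in exponential coordinates. Do the same for G, and let U ⊂ 𝔤 be its first layer.

We write δ_r for dilations, π for projections to the first layer, and B(R) for the ball about 1 in G. Let 𝔽 be the free nilpotent group of class s on U, with its Carnot metric. We use three standard facts.

**(F1)** [Gu] We have 1+d(1,exp Z) ≍ 1+max_i |Z_i|^{1/i}. The sub-Riemannian metric on G defined by U is quasi-isometric to d. The rescaled bracket δ_{1/r}[δ_r·,δ_r·] differs from the graded bracket by O(1/r).

**(F2)** [P1, P2, Br] Let F: G→H be a quasi-isometry, with translates F^g(h) = F(g)⁻¹F(gh). For any g_n ∈ G and r_n→∞, a subsequence of δ_{1/r_n}∘F^{g_n}∘δ_{r_n} converges locally uniformly to a bi-Lipschitz homeomorphism Ĝ→Ĥ. We call it a *blow-down at* (g_n,r_n). Its Pansu differential exists and is a graded isomorphism almost everywhere. By a diagonal argument, such a differential is itself a blow-down.

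**(F3)** [FS] In a Carnot group, every x is a product of boundedly many elements exp(tE). Here E ranges over a fixed basis of the first layer, and |t| ≤ C|x|.

**Lemma 1.** Every quasi-isometry F₀: G→H is at bounded distance from a smooth map F for which F⁻¹dF is bounded.

*Proof.* Follow [BR]. Take a separated net in G and normalize the translates of a bump function to a partition of unity (α_y). The supports have bounded diameter and multiplicity, and the gradients are bounded. Send g to the probability measure Σ α_y(g)δ_{F₀(y)}.

Let F(g) be the barycentre of this measure. The barycentre of Σα_iδ_{h_i} is the solution b of Σα_i log(b⁻¹h_i) = 0. Solving layer by layer shows that b exists, is unique, and is polynomial in the data. It commutes with left translations. After a left translation the data lie in a fixed compact set, which gives both bounds. ∎

Fix such an F. Its translates satisfy the same bounds.

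**Definition.** An ideal 𝔫 ⊂ 𝔥, with N = exp 𝔫, is **straight** if there are radii R_j→∞, smooth maps F_j: B(R_j)→H with F_j(1) = 1, and a linear isomorphism A: U→V₁ such that:

1. sup|F_j⁻¹dF_j| ≤ R_j^{o(1)};
2. sup|πF_j − Aπ| = o(R_j);
3. F_j mod N is the restriction of a homomorphism φ_j: G→H/N.

We identify homomorphisms with their differentials.

**Lemma 2.**

(a) Suppose (1) and (2) hold. Suppose also that F_j mod N is within distance R_j^{o(1)} of a homomorphism φ_j of norm at most R_j^{o(1)}. Then F_j can be modified to satisfy (1)–(3) with this φ_j.

(b) If 𝔫 is straight, there are c>0 and homomorphisms φ′_j: 𝔤→𝔥/[𝔫,𝔫] of norm at most R_j^{o(1)} that agree with φ_j modulo 𝔫 up to O(R_j^{−c}). They are surjective for large j.

*Proof.* (a) Put κ = (F_j mod N)⁻¹φ_j. Its coordinates and its derivative are bounded by R_j^{o(1)}, because the group law is polynomial. Replace F_j by F_j·σ(κ), where σ: H/N→H is a section that is linear in exponential coordinates.

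(b) Write R = R_j and ω = F_j⁻¹dF_j. By volume doubling, B(R) carries a Lipschitz probability density χ that vanishes on the boundary and satisfies ∫|∇χ| = O(1/R). Put ω̄ = ∫χω ∈ Hom(𝔤,𝔥). For X,Y ∈ 𝔤, the Maurer–Cartan equation reads

$$\omega([X,Y])-[\omega(X),\omega(Y)]=X\omega(Y)-Y\omega(X).$$

The form ω−ω̄ has values in 𝔫 and mean zero. Integrate against χ, and integrate by parts on the right. This gives

$$\bar\omega([X,Y])-[\bar\omega (X),\bar\omega (Y)]=O(R^{-1+o(1)})\pmod{[\mathfrak n,\mathfrak n]}.$$

We now use the Hörmander–Łojasiewicz inequality [Hö]. For a real polynomial map P with nonempty zero set Z, there are C,θ>0 with dist(x,Z) ≤ C(1+|x|)^C|P(x)|^θ. Hence ω̄ mod [𝔫,𝔫] is within O(R^{−c}) of a homomorphism φ′_j.

By (2) and another integration by parts, πω̄→Aπ. So φ′_j is eventually onto the abelianization, and is therefore surjective. ∎

## 3. Proof of Theorem B

Part (b) of the next lemma is a form of the Mautner phenomenon.

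**Lemma 3.** Let w be a uniformly continuous function on a Carnot group, and let X be horizontal.

(a) For fixed g and h, w(g exp tX) − w(h exp tX) = o(t) as t→∞.

(b) If w is right-invariant under exp ℝX, it is right-invariant under the normal closure of exp ℝX.

*Proof.* (a) The i-th layer of Ad(exp(−tX))log(g⁻¹h) is O(t^{i−1}). So the two points are at distance o(t). A uniformly continuous function on a geodesic space is coarsely Lipschitz.

(b) The function ν(h) = sup_g|w(gh)−w(g)| is continuous, symmetric and subadditive. Its zero set is a closed subgroup, with Lie algebra 𝔰. We show that 𝔰 is an ideal.

Divide by the largest ideal contained in 𝔰, and suppose that 𝔰 is still nonzero. Take a nonzero X′ ∈ 𝔰 as deep as possible in the lower central series. It is not central, so there is Y with Z = [X′,Y] ≠ 0 and [X′,Z] = 0. Conjugation by exp(tX′/ε) gives ν(exp(εY+tZ)) = ν(exp εY). Letting ε→0 gives Z ∈ 𝔰. This contradicts the choice of X′. ∎

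### The Engel quotient

The algebra 𝔥/𝔥⁴ is a semidirect product of ℝ with an abelian ideal, and the action has a Jordan block of size three. So H maps onto the Engel group

$$E=\{(u,p):u\in\mathbb R,\ p\in\mathbb R[T]_{\le2}\},\qquad (u,p)(u',p')=(u+u',\,p(T)+p'(T-u)).$$

The kernel of the character u is 𝔳. Let y be the coefficient of T² in p. It is also a character, and it is nonzero on 𝔳.

Composing with F, we regard u, p and y as functions on G. Lemma 1 gives

$$dp=(T-u)^2\,dy+(T-u)\,c+e,\tag{1}$$

where du, dy, c and e are bounded 1-forms.

The hyperplane 𝔳/𝔥² equals {Y ∈ V₁ : [Y,V₂] = 0}. In particular, 𝔳 is unique. Since gr 𝔤 ≅ gr 𝔥, the same formula defines a hyperplane W ⊂ U. Fix X ∈ U∖W. Let x be the character with x(X) = 1 and x(W) = 0, on any of G, Ĝ and 𝔽. Then

$$[Y,[X,Y]]\in\mathfrak g^4\qquad(Y\in W).\tag{2}$$

The next lemma is in the spirit of Xie's description of quasiconformal maps of filiform groups [X].

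**Lemma 4.** Let (û,p̂): Ĝ→E be a blow-down of F followed by the induced map Ĥ→E. Let ŷ be the coefficient of T² in p̂. Then û = λx with λ ≠ 0. Moreover, there is a nonzero μ ∈ W* such that ŷ(g exp Y) = ŷ(g)+μ(Y) for all g ∈ Ĝ and Y ∈ W.

*Proof.* The Pansu differentials map W onto 𝔳/𝔥², so Yû = 0 for Y ∈ W. Lemma 3(b) gives û = κ(x), where κ is Lipschitz and κ′ ≠ 0 almost everywhere.

Along horizontal curves, dp̂ = (T−û)²dŷ. Hence z = (∂_T p̂)(û) satisfies

$$Yz=0,\qquad Xz=2\kappa'(x)\hat y .$$

In gr 𝔤 we have [Y,[Y,X]] = 0. Applying this to z gives Y²(κ′ŷ) = 0 in the sense of distributions. So ŷ is affine on almost every Y-line, and by continuity on every Y-line.

By Lemma 3(a), the slope μ(Y) is independent of the line. The functional μ is linear, since μ(Y) = Yŷ. It is nonzero, since the Pansu differentials are surjective. Extend μ to a character and apply Lemma 3(b) to ŷ−μ. This shows that ŷ factors through the abelianization.

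Vector fields in the derived algebra therefore annihilate Xz. By induction,

$$(\operatorname{ad}_X^iY)\,z=-2\mu(Y)\,\kappa^{(i)}(x)\qquad(i\ge1).$$

Taking i = s shows that κ is a polynomial. It is Lipschitz and vanishes at 0, so it is linear. ∎

**Proposition 5.** For every ε>0 there is C with the following property. For all g ∈ G and R ≥ 1 there is λ ∈ ℝ such that

$$|u(gh)-u(g)-\lambda x(h)|\le CR^\varepsilon\qquad(h\in B(R)).$$

*Proof.* Define

$$\rho(\ell)=\sup\{|u(g\exp Y)-u(g)|:\ g\in G,\ Y\in W,\ |Y|\le\ell\}.$$

This function is continuous and nondecreasing. By Lemma 4 and (F2), ρ(ℓ) = o(ℓ). We first prove that

$$\gamma:=\limsup_{\ell\to\infty}\frac{\log(1+\rho(\ell))}{\log\ell}$$

is zero. Suppose γ>0.

**Step 1: choice of scales.** If γ<1, choose 0<α<γ<β<1. If γ = 1, choose 2/3<α<1<β.

We use the classical selection of Pólya peaks. There are arbitrarily large a for which ρ(r)/r^α attains its maximum over [1,a] at r = a. Given such an a, choose ℓ ≥ a maximizing ρ(r)/r^β over [a,∞). This produces ℓ_n→∞ such that M_n = ρ(ℓ_n) satisfies

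$$M_n\ge\ell_n^\alpha,\qquad M_n=o(\ell_n),\qquad \rho(t\ell_n)\le M_n\max(t^\alpha,t^\beta)\quad(t\ell_n\ge1).\tag{3}$$

Choose g_n ∈ G and Y_n ∈ W with |Y_n| ≤ 1 and |u(g_n exp ℓ_nY_n)−u(g_n)| ≥ M_n/2.

**Step 2: magnification.** Let ψ_n: 𝔽→G be the homomorphism with X ↦ M_nX and Y ↦ ℓ_nY for Y ∈ W. Let (u^{(n)},p^{(n)}) be the Engel components of F^{g_n}. On 𝔽, set

$$u_n=\frac{u^{(n)}\circ\psi_n}{M_n},\qquad p_n(T)=\frac{(p^{(n)}\circ\psi_n)(M_nT)}{M_n^2\ell_n}.$$

The coefficient of T² in p_n is y_n = y^{(n)}∘ψ_n/ℓ_n. The functions y_n are uniformly Lipschitz. By (3) and (F3),

$$|u_n(gh)-u_n(g)|\le C|h|^\alpha+o(1)\qquad(|h|\le1),$$

uniformly in g. On unit horizontal vectors, (1) becomes

$$dp_n=(T-u_n)^2dy_n+O\big((1+|u_n|)/M_n\big).$$

A subsequence therefore converges locally uniformly to a pair (u_∞,p_∞). The function u_∞ is uniformly continuous, and dp_∞ = (T−u_∞)²dy_∞ along horizontal lines. By the choice of g_n, the function u_∞ does not vanish identically on exp W.

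We have Xy_∞ = 0, because M_n = o(ℓ_n). Lemma 4, applied at (g_n,ℓ_n), shows that Yy_∞ = μ(Y) for a fixed nonzero μ ∈ W*.

Now fix g ∈ 𝔽 and apply Lemma 4 at (g_nψ_n(g),M_n). It shows that u_∞ is affine on the line g exp ℝX, with nonzero slope. By Lemma 3(a), this slope λ does not depend on g. By Lemma 3(b), u_∞−λx is invariant under the normal closure of exp ℝX.

**Step 3: the contradiction.** Fix Y ∈ W with μ(Y) ≠ 0. Restrict to the subgroup of 𝔽 generated by exp ℝX and exp ℝY, and let (x,η) be the coordinates on its abelianization. There u_∞ = λx+κ(η), where κ(η) = u_∞(exp ηY). Thus

$$Xp_\infty=0,\qquad Yp_\infty=\mu(Y)\,(T-\lambda x-\kappa(\eta))^2 .$$

For Z = [X,Y] we get Zp_∞ = −2λμ(Y)(T−λx−κ(η)). By induction, in the sense of distributions,

$$(\operatorname{ad}_Y^iZ)\,p_\infty=2\lambda\mu(Y)\,\kappa^{(i)}(\eta)\qquad(i\ge1).\tag{4}$$

So κ is a polynomial, and κ(0) = 0. If β<1, then (3) forces κ = 0.

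In the other case α>2/3. By (2), (3) and (F1), the element ψ_n(exp t[Y,Z]) has length O((M_nℓ_n²)^{1/4}) = o(M_n). On a path of that length starting at ψ_n(g), we have u^{(n)} = O(M_n). Hence (1) gives

$$p_n(g\exp t[Y,Z])-p_n(g)=o(M_n/\ell_n)\to0 .$$

So [Y,Z]p_∞ = 0, and (4) again gives κ = 0.

Thus u_∞(exp Y) = 0 whenever μ(Y) ≠ 0, and by continuity for all Y ∈ W. This contradicts Step 2. Therefore γ = 0.

**Step 4: variation along ker x.** The finitely many vectors Ad(exp iX)Y, with 0 ≤ i<s and Y in a basis of W, generate the Lie algebra of ker x. Apply (F3) in the free nilpotent group on these vectors. It shows that every v ∈ ker x ∩ B(R) is a product of boundedly many elements

$$\exp(iX)\exp(Y)\exp(-iX),\qquad Y\in W,\quad |Y|\le CR^s .$$

Since γ = 0, it follows that for every ε>0

$$|u(gv)-u(g)|\le C_\varepsilon R^\varepsilon\qquad(g\in G,\ v\in\ker x\cap B(R)).\tag{5}$$

**Step 5: variation across ker x.** All our bounds hold uniformly for translates of F. So we may take g = 1 and u(1) = 0, and we may assume R is large. Put κ(t) = u(exp tX) and ℓ = R^{s+1}. By (5), u = κ(x)+O(ℓ^ε) on B(Cℓ).

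Fix |t|,|r| ≤ 2R and put g₀ = exp tX. By Lemma 4 and (F2), there is a unit vector Y ∈ W such that

$$D=y(g_0\exp\ell Y)-y(g_0)$$

satisfies |D| ≥ c₀ℓ, with c₀>0 uniform. Define words

$$w_0=\exp\ell Y,\qquad w_{i+1}=\exp(rX)\,w_i\,\exp(-rX)\,w_i^{-1}.$$

The word w_s is trivial in G, so it describes a loop based at g₀. Its Y-segments lie at the levels x = t+ir, with signed multiplicities $(-1)^{s-i}\binom si$.

Each vertex of the loop is g₀h or g₀exp(ℓY)h, where log h is a combination of brackets each containing rX at least once. The i-th layer of log h is therefore O(Rℓ^{i−1}). By (F1), h has length O(ℓ/R). Hence y changes by ±D+O(ℓ/R) along each Y-segment.

The coefficient of T in (1) shows that c−2u dy is exact. So ∮u dy = O(ℓ) on our loop. The X-segments contribute O(R²+Rℓ^ε). Since κ = O(R) at the levels concerned, summing over the Y-segments gives

$$D\sum_{i=0}^s(-1)^{s-i}\binom si\kappa(t+ir)=O(\ell^{1+\varepsilon}).$$

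Thus the s-th differences of κ on [−R,R] are O(ℓ^ε). By Whitney's theorem [Wh], κ is within O(ℓ^ε) of a polynomial of degree less than s on that interval.

For small ε this polynomial is O(R) on [−R,R], so its coefficient of tⁱ is O(R^{1−i}). Hence κ(t) = λt+O(ℓ^ε) for |t| ≤ C√R. Therefore u = λx+O(R^{(s+1)ε}) on B(√R). As ε is arbitrary, the proposition follows. ∎

*Proof of Theorem B.* Choose (g_j,R_j) whose blow-down is a graded isomorphism. The maps F^{g_j} satisfy conditions (1) and (2) in the definition of a straight ideal. By Proposition 5 and Lemma 2(a), 𝔳 is straight. Lemma 2(b) gives an epimorphism 𝔤→𝔥/[𝔳,𝔳].

Since dim 𝔤/𝔤⁴ = dim 𝔥/𝔥⁴, its kernel lies in 𝔤⁴. Let 𝔳′ be the preimage of 𝔳/[𝔳,𝔳]. Then [𝔳′,𝔳′] lies in the kernel. So 𝔤 satisfies the hypothesis of the theorem, and 𝔤/[𝔳′,𝔳′] maps onto 𝔥/[𝔳,𝔳].

By symmetry and the uniqueness of these ideals, there is also an epimorphism in the other direction. Both are therefore isomorphisms. ∎

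## 4. Proof of Theorem A

After multiplying by a Euclidean factor, we may assume the dimension is 6. We use de Graaf's classification [dG]. By Pansu's theorem, it suffices to separate algebras with the same graded algebra. The classification contains exactly six such families with more than one member.

We list them by the differentials of a dual basis, writing wedge products by juxtaposition. In every case dc = ab, and unlisted basis elements are closed.

| | Other differentials | Names in [dG] |
|---|---|---|
| I | de = ac+σ, with σ = 0, bp, pq | L₆,₃, L₆,₅, L₆,₁₀ |
| II | de = ac, df = ae+ε₁bc+ε₂bp, with (ε₁,ε₂) = (0,0), (1,0), (0,1), (1,1); also de = ac+bp, df = ae+cp | L₆,₇, L₆,₆, L₆,₁₂, L₆,₁₁; L₆,₁₃ |
| III | de = ac+δbp, df = bc+εap, with (δ,ε) = (0,0), (1,0), (1,±1) | L₆,₉, L₆,₂₄(ε) |
| IV | de = ac, df = ae+εbc, dg = bf−ce, with ε = 0, 1 | L₆,₁₆, L₆,₁₄ |
| V | de = ac, with (df,dg) = (ae,af), (ae,af+bc), (ae+bc,af+be) | L₆,₁₈, L₆,₁₇, L₆,₁₅ |
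| VI | de = ac+εbp, df = ap, with ε = 0, 1 | L₆,₂₅, L₆,₂₃ |

Apply Theorem B with 𝔳 = ker a. This ideal is abelian for the first member of each of I, II, V and VI, so those members are QI-rigid. The dimensions of [𝔳,𝔳] are 1, 2 in family IV and 0, 1, 2 in family V. This settles IV, V and VI.

The remaining algebras are separated by their real cohomology algebras, which are quasi-isometry invariants [Sa, GK].

**Family I.** For σ = bp, the space d(Λ²) has basis

abp, abq, abc, acp, acq+bpq, abe+bcp.

For σ = pq, it has basis

abp, abq, apq, acp, acq, abc−bpq, abe−cpq.

The second Betti numbers are therefore 7 and 6.

**Family II.** For L₆,₁₃, the space d(Λ²) has basis abp, abc, acp, abe, bcp, aep, abf+ace, d(ef). Hence b₂ = 4. For the other members it has basis

abp, abc, acp, abe, abf+ace+ε₂bcp, aep+ε₁bcp, acf−ε₁bce+ε₂bep.

For these b₂ = 5, and H² has basis

$$ap,\quad bp,\quad bc,\quad z=af+\varepsilon_1be+\varepsilon_2cp,\quad \zeta=bf-ce .$$

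In the corresponding coordinates t₁,…,t₅, the cubing map H²→H⁶ is proportional to

$$\pm t_1t_5^2\pm t_2t_4t_5\pm\varepsilon_1\varepsilon_2t_4^3 .$$

This cubic is irreducible exactly when ε₁ε₂ ≠ 0. This separates L₆,₁₁.

The plane P = ⟨a,b⟩ ⊂ H¹ is canonical, because a∧b spans the kernel of Λ²H¹→H². The space P·H² is spanned by

$$a\zeta=abf-ace,\qquad bz=-abf+\varepsilon_2bcp,\qquad b\zeta=-bce .$$

The only possible relation among them comes from the exact form

$$abf+ace+\varepsilon_2bcp=-a\zeta-2bz+3\varepsilon_2bcp .$$

So dim P·H² is 2 for L₆,₆ and 3 for L₆,₁₂.

**Family III.** Here H² has basis ae+δcp, af+be, bf−εcp, ap, bp. In the corresponding coordinates, the cubing map is proportional to

$$(\delta t_1-\varepsilon t_3)(t_1t_3-t_2^2).$$

It vanishes for (δ,ε) = (0,0). For (1,0), (1,1) and (1,−1), it defines a real conic together with a line. The line is respectively tangent to the conic, secant to it, and disjoint from it. So the four algebras are separated. ∎

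## 5. Proof of Theorem C

Let q: 𝔽→G be the homomorphism that is the identity on U. Call a vector-valued function on 𝔽 *affine* if it is a homomorphism plus a constant. Affine functions descend to G.

Every linear map A: U→gr 𝔥 extends to a homomorphism Â: 𝔽→Ĥ. Let γ: [0,1]→𝔽 be a horizontal polygon starting at 1, with velocity γ̇ ∈ U. For continuous v: 𝔽→V_m, put

$$I_A(\gamma,v)=\int_0^1\operatorname{Ad}(\hat A\gamma)\,[A\dot\gamma,\,v\circ\gamma]\,dt .$$

If γ is a loop and v is Lipschitz, integration by parts gives

$$I_A(\gamma,v)=-\int\operatorname{Ad}(\hat A\gamma)\,d(v\circ\gamma).\tag{6}$$

This vanishes for affine v. For constant v that is clear. For a homomorphism v, differentiate at τ = 0 the fact that the control (A+τv)γ̇ develops to a loop.

### A Liouville theorem

For m = 1, the next lemma is a version of the rank-one criterion for finite Tanaka prolongation; see [OW].

**Lemma 6.** Let m<k(𝔥), and let A: U→V₁ be an isomorphism. Suppose v: 𝔽→V_m is continuous and I_A(γ,v) = 0 for every polygonal horizontal loop γ at 1. Then v is a polynomial. In particular, v is affine if v(x) = O(|x|^{3/2}) at infinity.

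*Proof.* Define f(x) = v(x) − Ad(Âx)⁻¹I_A(γ,v), where γ is any horizontal polygon from 1 to x. This is well defined, and it is continuous by (F3). Its layers satisfy f_m = v and

$$Xf_{i+1}=-[AX,f_i]\qquad(X\in U,\ m\le i<s).\tag{7}$$

Let 𝔣 be the complexified Lie algebra of 𝔽. Let 𝓜 be the graded module over its enveloping algebra presented by (7). Its generators are the coordinates of the f_i, placed in degree s−i. We claim that 𝓜 is finite-dimensional.

The quotient 𝓜/𝔣²𝓜 is a finitely generated module over Sym(U⊗ℂ). Its fibre at θ ∈ U*⊗ℂ is dual to the space of solutions (Y_m,…,Y_s) of

$$\theta(X)Y_{i+1}=-[AX,Y_i].$$

Suppose θ ≠ 0 and there is a nonzero solution. Then Y_m ≠ 0. On the span of the Y_i, all the operators ad(AX) are multiples of a single operator. So the derived algebra annihilates Y_m, and ad Y_m has rank at most one. This is excluded. Hence 𝓜/𝔣²𝓜 is supported at the origin, and it is finite-dimensional.

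Choose graded ideals 𝔣² = 𝔞₀ ⊃ 𝔞₁ ⊃ ⋯ ⊃ 0 with 𝔞_i = ℂZ_i⊕𝔞_{i+1}, where Z_i is homogeneous and central modulo 𝔞_{i+1}. Suppose 𝓜/𝔞_i𝓜 is finite-dimensional. By the graded Nakayama lemma, 𝓜′ = 𝓜/𝔞_{i+1}𝓜 is finitely generated over ℂ[Z_i].

On the finite-dimensional module 𝓜′/(Z_i−1)𝓜′, the element Z_i acts as the identity. It also has trace zero, since it is a sum of commutators. So this module vanishes. Thus 𝓜′ is a torsion module, and hence finite-dimensional. The claim follows by induction.

All homogeneous left-invariant operators of large degree therefore annihilate v as a distribution. Mollification and Taylor's formula show that v is a polynomial. The growth bound leaves only terms of weighted degree at most one. ∎

### From a Liouville theorem to an estimate

Let 𝒱 be a family of L-Lipschitz maps from open subsets of 𝔽 to a Euclidean space. A **magnification** of 𝒱 is a continuous map v on 𝔽, of growth O(|x|^{3/2}), that is a locally uniform limit

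$$v=\lim_n\frac{v_n(x_n\delta_{r_n}\,\cdot)-\ell_n}{M_n}.$$

Here v_n ∈ 𝒱, the ℓ_n are affine, M_n→∞ and M_n ≤ Lr_n.

Let e_v(x,r) be the uniform distance from v to the affine functions on the ball B(x,r) ⊂ 𝔽. The next lemma is a Campanato iteration, proved by the compactness method of regularity theory.

**Lemma 7.** Suppose every magnification of 𝒱 is affine. Then for each ε ∈ (0,1) there is C such that e_v(x,r) ≤ Cr^ε whenever v ∈ 𝒱, r ≥ 1 and B(x,Cr^C) ⊂ dom v.

*Proof.* Put w(t) = max(t^ε,t). We claim there is K ≥ 2 with the following property. If r ≥ 1, B(x,2Kr) ⊂ dom v and e_v(x,r)>K, then there are x′ and r′ with

$$d(x,x')\le Kr,\qquad1\le r'\le Kr,\qquad e_v(x',r')>2\,w(r'/r)\,e_v(x,r).\tag{8}$$

Suppose this fails for K = n at (v_n,x_n,r_n). Put M_n = e_{v_n}(x_n,r_n), and normalize using a best affine approximation. The normalized maps are bounded by 1 on the unit ball. They satisfy e(1,1) = 1, and e(x′,t) ≤ 2w(t) for |x′| ≤ n and 1/r_n ≤ t ≤ n.

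The slopes of best approximations on B(x′,t) and B(x′,2t) differ by O(w(t)/t). Summing over dyadic t ≥ 1 gives growth O(|x| log|x|). Summing over dyadic t ≤ 1 gives, on compact sets, oscillation O(t^ε) on balls of radius t ≥ 1/r_n. So a subsequence converges to a magnification with e(1,1) = 1. This contradiction proves the claim.

Now suppose e_v(x,r)>Kr^ε, and iterate (8). Since w is submultiplicative, the i-th ball satisfies

$$e_v(x_i,r_i)>2^i\,w(r_i/r)\,e_v(x,r).$$

Because w(r_i/r) ≥ r^{−ε}, this exceeds K, so the iteration can continue. Because w(r_i/r) ≥ r_i/r and e_v(x_i,r_i) ≤ Lr_i, it also forces 2ⁱ<Lr. This is a contradiction after O(1+log r) steps. All the balls used lie in B(x,Cr^C) for a suitable C. ∎

### Straightening the layers

**Proposition 8.** Under the hypothesis of Theorem C, if k ≥ 2 then 𝔥² is straight.

*Proof.* Take 𝒱 = {πFq}, and let v be a magnification. Write

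$$\pi Fq(x_n\delta_{r_n}x)=b_n+r_nA_n\pi(x)+M_n\tilde v_n(x),\qquad \tilde v_n\to v .$$

The A_n are bounded. Pass to a subsequence with A_n→A and ε_n = M_n/r_n→ε_∞. By hypothesis, the blow-down at (q(x_n),r_n) is a graded isomorphism. Hence Aπ+ε_∞v is affine with invertible linear part. If ε_∞>0, then v is affine.

Suppose ε_∞ = 0, so that A is invertible. Fix a polygonal horizontal loop γ at 1, and put

$$w_n=\tilde v_n\circ\gamma,\qquad c_n=A_n\pi\gamma,\qquad c_n'=c_n+\varepsilon_nw_n .$$

The curves c_n and c′_n are uniformly Lipschitz, and both converge to Aπγ. Realize Ĥ as a matrix group, and let S_n and S′_n be their developments in Ĥ. Thus Ṡ_n = S_nċ_n and S_n(0) = 1, and likewise for S′_n. Both developments converge uniformly to Âγ.

Since S_n = Â_nγ, we have S_n(1) = 1. The curve Fq(x_nδ_{r_n}γ) is a loop in H with speed O(r_n). After applying δ_{1/r_n}, its velocity is ċ′_n+O(1/r_n). By (F1),

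$$S_n'(1)=1+O(1/r_n)=1+o(\varepsilon_n).$$

Differentiate S′_nS_n⁻¹ and integrate by parts:

$$\frac{S_n'(1)-1}{\varepsilon_n}=(S_n'(1)-1)\,w_n(0)-\int_0^1S_n'\,(\dot c_n'w_n-w_n\dot c_n)\,S_n^{-1}\,dt .$$

The velocities converge weak-* and the other factors converge uniformly. In the limit, I_A(γ,v) = 0. By Lemma 6, v is affine.

Lemma 7 and (F1) now show that, for every g, the map πF^g is within R^{o(1)} of a homomorphism on B(R). Choose radii along which a blow-down exists, and apply Lemma 2(a). ∎

**Proposition 9.** If 2 ≤ m<k(𝔥) and 𝔥ᵐ is straight, then 𝔥ᵐ⁺¹ is straight.

*Proof.* Take F_j, φ_j and A as in the definition. Then πF_j = A_jπ with A_j→A. This property persists when the balls are shrunk.

Lemma 2(b) gives homomorphisms φ′_j: 𝔤→𝔥/𝔥ᵐ⁺¹ that agree with φ_j modulo 𝔥ᵐ up to O(R_j^{−c}). For a small fixed c′>0, the two resulting maps into H/exp 𝔥ᵐ are at bounded distance on B(R_j^{c′}). Shrink the balls and apply Lemma 2(a). We may then assume that φ′_j lifts φ_j. Thus

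$$F_j\equiv\varphi_j'\exp(v_j)\pmod{\exp\mathfrak h^{m+1}},\qquad v_j:B(R_j)\to V_m .$$

Let Λ_j = R_j^{o(1)} ≥ 1 bound the norms of φ′_j and F_j⁻¹dF_j. We drop the index j and regard v as a function on a domain in 𝔽.

Let γ be a polygonal horizontal loop at 1, and suppose xδ_rγ lies in this domain. We claim that

$$|I_{A_j}(\gamma,\,v(x\delta_r\,\cdot))|\le C(\gamma)\Lambda^2.\tag{9}$$

For r ≤ Λ this follows from (6), since v is O(Λ)-Lipschitz. Suppose r ≥ Λ. Lift φ′|_U linearly to 𝔥, and extend the lift to a homomorphism φ̃: 𝔽→H. Consider the two loops φ̃(δ_rγ) and Fq(xδ_rγ) in H.

Apply δ_{1/r}, using the rescaled group law. Call the resulting loops S and S′, and their velocities ξ and ξ′. Both velocities are A_jγ̇+O(Λ/r), and

$$\xi'-\xi=r^{-m}\tfrac{d}{dt}\,v(x\delta_r\gamma)+O(\Lambda r^{-m})=O(\Lambda r^{1-m}).$$

The loop S′S⁻¹ has velocity Ad(S)(ξ′−ξ). The integral of the velocity of a loop is quadratic in its speed, when that speed is bounded. Hence

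$$\int_0^1\operatorname{Ad}(S)(\xi'-\xi)\,dt=O(\Lambda^2r^{2-2m}).$$

By (F1), Ad(S) = Ad(Â_jγ)+O(Λ/r). Multiplying by rᵐ, and using m ≥ 2 and (6), gives (9).

Take 𝒱 = {v_j/Λ_j²}. By (9), every magnification of 𝒱 satisfies I_A(γ,·) = 0 for all loops γ. So it is affine, by Lemma 6.

Apply Lemma 7, letting ε tend to zero sufficiently slowly with j. We obtain radii r_j→∞ such that Λ_j = r_j^{o(1)} and v_j is within r_j^{o(1)} of a homomorphism ℓ_j: G→V_m on B(r_j). The norm of ℓ_j is at most r_j^{o(1)}.

Since V_m is central modulo 𝔥ᵐ⁺¹, the map φ′_j exp(ℓ_j) is a homomorphism. Lemma 2(a) finishes the proof. ∎

*Proof of Theorem C.* For k = 1 the statement follows from Pansu's theorem. For k ≥ 2, Propositions 8 and 9 show that 𝔥ᵏ is straight. Lemma 2(b) gives an epimorphism 𝔤→𝔥/[𝔥ᵏ,𝔥ᵏ], and it necessarily annihilates [𝔤ᵏ,𝔤ᵏ].

The hypotheses depend only on the graded algebra, so there is also an epimorphism in the other direction. The two quotients are therefore isomorphic. If 𝔥ᵏ is abelian, then 𝔤 maps onto 𝔥, and the two have equal dimension. ∎

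### Proof of Corollary D

(1) Use Pansu's theorem in class at most 2, and Theorem B otherwise.

(2) For n ≤ 3, use Pansu's theorem. For n ≥ 4, every global quasiconformal homeomorphism of this Carnot group is graded affine [KMX, Theorem 7.1]. So Theorem C applies.

The elements of V_m⊗ℂ of rank at most one form a closed cone that is invariant under the diagonal torus. If this cone is nonzero, it contains a root vector E_{i,i+m}. That vector has rank n−1−m. Hence k = n−2. Since 2k>s = n−1, the ideal 𝔥ᵏ is abelian.

(3) The graded automorphisms of gr 𝔥 act on V₁ by similarities for a suitable inner product. So every bi-Lipschitz homeomorphism of Ĥ is 1-quasiconformal, and hence smooth and conformal [CC]. By [CO], a conformal map of a Carnot group is affine, or else is a Möbius map of a rank-one Iwasawa group. A globally defined Möbius map fixes infinity and is again affine. So Theorem C applies.

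The algebra gr 𝔥 is free in degrees below d, and commuting elements of a free Lie algebra are proportional. For nonzero Y ∈ V_m⊗ℂ with 2 ≤ m ≤ d−2, the map ad Y is therefore injective on V₁⊗ℂ. For m = 1, it is nonzero on both V₁⊗ℂ and V₂⊗ℂ. Hence k ≥ d−1>s/2, and 𝔥ᵏ is abelian. ∎

## References

- [AY] G. Antonelli, R. Young, *Ergodic maps and the cohomology of nilpotent Lie groups*, 2025.
- [BR] U. Bader, C. Rosendal, *Coarse equivalence and topological couplings of locally compact groups*, Geom. Dedicata 196 (2018).
- [Br] E. Breuillard, *Geometry of locally compact groups of polynomial growth and shape of large balls*, Groups Geom. Dyn. 8 (2014).
- [CC] L. Capogna, M. Cowling, *Conformality and Q-harmonicity in Carnot groups*, Duke Math. J. 135 (2006).
- [Co] Y. Cornulier, *On the quasi-isometric classification of locally compact groups*, arXiv:1212.2229.
- [CO] M. Cowling, A. Ottazzi, *Conformal maps of Carnot groups*, arXiv:1312.6423.
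- [Da] K. Das, *Integrable measure equivalence and Gromov's conjecture on nilpotent groups*, arXiv:2611.12009.
- [dG] W. de Graaf, *Classification of 6-dimensional nilpotent Lie algebras over fields of characteristic not 2*, J. Algebra 309 (2007).
- [DLT] T. Delabie, C. Llosa Isenrich, R. Tessera, *Lᵖ measure equivalence of nilpotent groups*, arXiv:2505.17865.
- [FM] B. Farb, L. Mosher, *Problems on the geometry of finitely generated solvable groups*, arXiv:math/0005184.
- [FS] G. Folland, E. Stein, *Hardy Spaces on Homogeneous Groups*, Princeton, 1982.
- [GK] T. Gotfredsen, D. Kyed, *Cohomological induction and uniform measure equivalence*, arXiv:1904.03862.
- [GLP] J. García-Mejía, C. Llosa Isenrich, G. Pallier, *On the Dehn functions of central products of nilpotent groups*, arXiv:2310.11144.
- [Gu] Y. Guivarc'h, *Croissance polynomiale et périodes des fonctions harmoniques*, Bull. Soc. Math. France 101 (1973).
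- [Hö] L. Hörmander, *On the division of distributions by polynomials*, Ark. Mat. 3 (1958).
- [KMX] B. Kleiner, S. Müller, X. Xie, *Rigidity of flag manifolds*, arXiv:2201.01648.
- [LPT] C. Llosa Isenrich, G. Pallier, R. Tessera, *Cone-equivalent nilpotent groups with different Dehn functions*, arXiv:2008.01211.
- [MST] M. Mukherjee, S. Samanta, S. Thandar, *Cohomology and multiplicative gaps for quasi-isometries of nilpotent groups*, arXiv:2610.13055.
- [OW] A. Ottazzi, B. Warhurst, *Contact and 1-quasiconformal maps on Carnot groups*, arXiv:1001.3817.
- [P1] P. Pansu, *Croissance des boules et des géodésiques fermées dans les nilvariétés*, Ergodic Theory Dynam. Systems 3 (1983).
- [P2] P. Pansu, *Métriques de Carnot–Carathéodory et quasiisométries des espaces symétriques de rang un*, Ann. of Math. 129 (1989).
- [Sa] R. Sauer, *Homological invariants and quasi-isometry*, Geom. Funct. Anal. 16 (2006).
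- [Sh] Y. Shalom, *Harmonic analysis, cohomology, and the large-scale geometry of amenable groups*, Acta Math. 192 (2004).
- [Wh] H. Whitney, *On functions with bounded nth differences*, J. Math. Pures Appl. 36 (1957).
- [X] X. Xie, *Quasiconformal maps on model filiform groups*, Michigan Math. J. 64 (2015).
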